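\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PR}{\mathrm{P}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\F}{\mathcal F}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\id}{id}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fait}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\title{The largest faces of divisible convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
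We prove that the boundary faces of maximal dimension of any divisible convex set are themselves divisible. Unless they are points, they all come from finitely many compact totally geodesic subspaces of the quotient, each of which is reducible or locally symmetric of higher rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a finite-dimensional real vector space. An open set $\Omega\subset\PR(V)$ is \emph{properly convex} if some affine chart contains it as a bounded convex set. It is \emph{divisible} if moreover a discrete group $\Gamma\subset\PGL(V)$ preserves it with compact quotient; one then says that $\Gamma$ \emph{divides} $\Omega$. See \cite{survey} for an introduction to these sets. The boundary $\partial\Omega$ is partitioned into \emph{faces}, each of which is a properly convex open subset of the subspace it spans. We are interested in two questions. Which convex sets occur as faces? Can the faces be read from subgroups of $\Gamma$?

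\subsection{Known results on faces}

By a theorem of Vey \cite{vey}, any divisible convex set is a \emph{join} $\Omega_1*\dots*\Omega_l$ of irreducible divisible ones, which means that the cone over it is the direct sum of the cones over the $\Omega_i$. Conversely, a join of divisible convex sets is divisible. The faces are understood for two kinds of irreducible sets.
\begin{itemize}
\item If $\Omega$ is \emph{symmetric}, then it is an ellipsoid or the projectivised cone of positive definite Hermitian matrices of size at least $3$ over a real division algebra; in the second case it has \emph{higher rank}. Its faces are symmetric, hence divisible by Borel \cite{borel}.
\item If $\Omega$ is \emph{strictly convex}, then its faces are points. Benoist \cite{CD1} showed that this happens exactly when $\Gamma$ is Gromov-hyperbolic, and that $\partial\Omega$ is then $\mathcal C^1$.
\end{itemize}
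The remaining irreducible sets exist in every dimension at least $3$, and may have ellipsoids among their faces (Blayac--Viaggi \cite{BV}). Using Zimmer's rank rigidity theorem \cite{zimmer}, Blayac obtained the following general information on their boundary.

\begin{fait}[\cite{blayac}]\label{blayac}
If $\Omega$ is divisible, irreducible and not symmetric, then the extremal points are dense in $\partial\Omega$.
\end{fait}

The non-trivial faces themselves have been described under additional hypotheses. In dimension $3$, Benoist \cite{CD4} proved that they are the edges of properly embedded triangles, which cover finitely many compact surfaces in the quotient. Bobb \cite{bobb} proved that properly embedded simplices of codimension one behave in the same way in all dimensions. Islam--Zimmer \cite{IZ,IZ2} and Weisman \cite{weisman} related the faces to the peripheral subgroups when $\Gamma$ is assumed to be relatively hyperbolic.

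\subsection{Faces of maximal dimension}

We answer both questions for the faces of $\partial\Omega$ of maximal dimension, with no hypothesis on that dimension, on $\Omega$ or on $\Gamma$.

\begin{thm}\label{thm:div}
Let $\Omega$ be a divisible convex set. Then every face of $\partial\Omega$ of maximal dimension is a divisible convex set. Up to projective equivalence, there are only finitely many such faces.
\end{thm}

In general these faces are not divided by their stabilisers in $\Gamma$, since there may be uncountably many of them. They are instead accounted for by \emph{periodic slices}, that is, non-empty intersections $\Omega\cap\PR(W)$ on which the stabiliser of the subspace $W$ in $\Gamma$ acts cocompactly.

\begin{thm}\label{thm:main}
Let $\Gamma$ divide $\Omega$, and assume that $\Omega$ is not strictly convex. Then there is a $\Gamma$-invariant family of periodic slices of the form $B*\Sigma$, finite modulo $\Gamma$, such that:
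\begin{enumerate}
\item $B$ is divisible or empty;
\item $\Sigma$ is a point, or irreducible, divisible and strictly convex, or irreducible and symmetric of higher rank;
\item the faces of $\partial\Omega$ of maximal dimension are exactly the joins $B*\Phi$, where $\Phi$ is a face of $\partial\Sigma$ of maximal dimension (empty if $\Sigma$ is a point).
\end{enumerate}
\end{thm}

For instance, if all faces have dimension at most one, then each segment of $\partial\Omega$ lies in an edge of a periodic triangle, as in Benoist's theorem. Since the existence of periodic slices is part of the statement, we also get the following by-product (compare \cite[App.\,A]{DGK}).

\begin{cor}\label{cor}
A group dividing a convex set which is not strictly convex contains $\Z^2$.
\end{cor}

The closest Riemannian result is the theorem of Bangert--Schroeder \cite{BS} on closed flats in real-analytic manifolds of non-positive curvature. We do not know whether Theorem~\ref{thm:div} holds for faces of smaller dimension.

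\subsection{Organisation of the paper}

Section~\ref{sec:rem} sets up the language of cones and Benz\'ecri's renormalisation.

In Section~\ref{sec:apex} we study the \emph{apexes} of a face $F$ of maximal dimension, namely the points $v$ such that $F*v$ is properly embedded in $\Omega$. We aim to show that they form an affine space, so that together with $F$ they span a Siegel domain similar to those of \cite{vinberg}.

In Section~\ref{sec:edge} we consider the simplest families of apexes, called \emph{edges}. We show that two edges in a suitable relative position produce automorphisms of $F$.

In Section~\ref{sec:ent} we prove that this position does occur. The tool is entropy, for measures invariant under a higher-rank abelian group; this is inspired by measure rigidity, as in \cite{EK}.

In Section~\ref{sec:big} we use the automorphisms to build an affine space of apexes so large that no other apex can exist.

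In Section~\ref{sec:proof} we deduce periodicity, identify the slice by means of Fact~\ref{blayac}, and conclude.

\section{Reminders on convex cones}\label{sec:rem}

\subsection{Faces and norms}

A \emph{cone} is a non-empty open convex cone $D$, in a finite-dimensional real vector space, whose closure contains no line. We write $u\leq u'$ if $u'-u\in\ov D$, and $\R_+=[0,\infty)$. A linear map or form is \emph{positive} if it preserves the order; the positive forms make up the closure of the dual cone $D^*$. We write $e\asymp e'$ if $K^{-1}e\leq e'\leq Ke$ for some $K>0$, which for sequences must be uniform. The letter $K$ denotes constants that may change from line to line.

The \emph{face} of $e\in\ov D$ is $E=\{e'\in\ov D: e'\asymp e\}$. It is a cone in its span $V_E$, where its boundary $\partial E$ is taken. From now on dimensions are linear: $\dim E=\dim V_E$. The set $e^\perp$ of positive forms vanishing at $e$ is the closure of a face of $D^*$, with which we identify it. A point $e\neq0$ is \emph{extremal} if its face is a ray, \emph{exposed} if $\R_+e=\ov D\cap\Ker\beta$ for a positive form $\beta$, and \emph{smooth} if $e^\perp$ is a ray. Almost every point of $\partial D$ is smooth. By Straszewicz's theorem, any extremal positive form is a limit of positive forms vanishing at smooth points.

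Each $p\in D$ defines a norm $\|u\|_p=\inf\{s>0:-sp\leq u\leq sp\}$, which decreases as $p$ increases, and a distance $\dist_p$. We often use that
\begin{equation}\label{eq:tangent}
\|u\|_{p+se}\underset{s\to\infty}{\longrightarrow}0\quad\text{if all elements of $e^\perp$ vanish on $u$.}
\end{equation}
Indeed, for $\delta>0$, the non-zero elements of $e^\perp$ are positive on $\delta p\pm u$, so that $\delta p\pm u+se\in D$ for $s$ large.

\subsection{Renormalisation}

We fix $\Gamma$ dividing $\Omega$, and a cone $C\subset V$ over $\Omega$. By Selberg's lemma we may assume that $\Gamma$ is torsion-free. The group $G$ of all lifts of elements of $\Gamma$ that preserve $C$ acts freely, properly and cocompactly on $C$. It also does so on $C^*$ \cite{vinberg}, so that whatever we prove for $C$ holds for $C^*$.

To \emph{renormalise at} a sequence $(p_n)_n$ of $C$ means to choose $g_n\in G$ such that $g_np_n$ converges in $C$, to apply $g_n$ to the objects under consideration, and to pass to the limit along a subsequence. Vectors and linear maps that are bounded for $\|\cdot\|_{p_n}$ then have limits.

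More generally, for any cone $D$ and $p_n\in D$, Benz\'ecri's theorem \cite{benzecri} provides linear isomorphisms $g_n$ such that $g_n(D,p_n)$ subconverges to a pointed cone $(D',p)$. We call $D'$ a \emph{limit} of $D$. By the same theorem, the limits of $D$ contain a \emph{minimal set}: a non-empty set of cones, stable under limits, each of which is a limit of all the others.

The following construction is classical; compare \cite{CD4,IZ}.

\begin{fait}\label{zoom}
Let $e,o\in\ov D$ with $e+o\in D$, and let $E$ be the face of $e$. Assume that $\eps_n\to0^+$ and $g_n(D,e+\eps_no)\to(D',p)$. Up to extraction, the limits
\[S=\lim g_n|_{V_E},\qquad R=\lim\eps_ng_n,\qquad T=\lim g_n^{-1},\qquad \hat\varphi=\lim\eps_n^{-1}\varphi\circ g_n^{-1}\quad(\varphi\in e^\perp)\]
exist and are positive. Moreover $T(\ov{D'})\subset\ov E$, and $TS=\id$, $TR=0$, $\hat\varphi S=0$, $\hat\varphi R=\varphi$.
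\end{fait}
\begin{proof}
These are sequences of positive maps. They are bounded, because they are bounded on $e$, on $e+o$, and (for the last two) on $g_n(e+\eps_no)$. We have $Tp=e$, whence the inclusion. The identities are immediate.
\end{proof}

\subsection{Frames}

A \emph{frame} of size $r$ in $D$ consists of $w_1,\dots,w_r\in\ov D$ and of positive forms $\beta_1,\dots,\beta_r$ such that $\beta_i(w_j)=\delta_{ij}$. We set $w_I=\sum_{i\in I}w_i$. Any cone of dimension at least $2$ has a frame of size $2$.

\begin{lemma}\label{frame}
Let $r$ be the largest size of a frame in the cones of a minimal set. There is $K$ such that any frame of size $r$ in one of these cones $D$ satisfies $\sum_iw_i\in D$, and $u\leq K\sum_i\beta_i(u)w_i$ for all $u\in\ov D$.
\end{lemma}

Thus the closure of the face of $w_I$ is defined in $\ov D$ by $\beta_j=0$ for $j\notin I$. In particular $w_i$ is exposed, and dually $\sum_{j\neq i}w_j$ is smooth.

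\begin{proof}
Take $o\in D$. If $e=\sum_iw_i$ is not in $D$, pick $\varphi\in e^\perp$ with $\varphi(o)=1$. In the notation of Fact~\ref{zoom}, the pairs $(Sw_i,\beta_iT)$ and $(Ro,\hat\varphi)$ form a frame of size $r+1$, which is absurd. If all the $\beta_i$ vanish at some non-zero $e\in\ov D$, then we get the same contradiction from $(Rw_i,\hat\beta_i)$ and $(Se,\kappa T)$, where $\kappa$ is positive and $\kappa(e)=1$. By Benz\'ecri's theorem there is therefore a uniform $K$ such that $u\leq K\max_i\beta_i(u)\sum_iw_i$ on $\ov D$. Apply this to the frame with vectors $(\beta_i(u)+\eps)w_i$, and let $\eps\to0$.
\end{proof}

\section{Apexes}\label{sec:apex}

Let $m$ be the largest dimension of a face contained in $\partial C$; such faces of dimension $m$ are called \emph{large}. Theorem~\ref{thm:div} is trivial if $m=1$, so we assume $m\geq2$.

\subsection{Cones over large faces}

\begin{defi}
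An \emph{apex} of a large face $F$ is a vector $v\in\ov C\smallsetminus\ov F$ such that $v+\partial F\subset\partial C$.
\end{defi}

\begin{lemma}\label{basic}
The integer $m$ is the same for $C$ and $C^*$. Let $F$ be a large face.
\begin{enumerate}
\item We have $F+u\subset C$ for all $u\in\ov C\smallsetminus\ov F$. The positive forms vanishing on $F$ form a ray $\R_+\alpha$.
\item A non-zero $v\in\ov C$ is an apex of $F$ if and only if there is a positive projection $P_v:V\to V_F$ with $P_vv=0$. In this case $v^\perp=\ov{F^*}\circ P_v$ is a large face of $C^*$ with apex $\alpha$, the projection $P_v$ is unique, and $\ov C\cap\Ker P_v=\R_+v$.
\item If $v$ is an apex of two large faces $F$ and $F'$, with projections $P_v$ and $P'_v$, then $P'_v$ restricts to an isomorphism $\iota:F\to F'$, with inverse $P_v$. We call it the \emph{perspectivity} from $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
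Renormalise at $e+\eps_no$, where $e\in F$ and $o\in C$, and use Fact~\ref{zoom}. The forms $\beta T$, for $\beta\in F^*$, vanish on $Ro\neq0$. Hence $\partial C^*$ has a face of dimension at least $m$, and the first claim follows by symmetry.

(1) The relatively open convex set $F+\R_{>0}u$ has dimension $m+1$, so it lies in $C$. Suppose that $\dim e^\perp\geq2$. Take $\alpha_1\neq0$ on the relative boundary of $e^\perp$, and $\alpha_2$ in its relative interior. For each $\delta>0$ there is $u\in\ov C$ with $\alpha_1(u)<\delta\alpha_2(u)$. Normalising $Ru$ and letting $\delta\to0$, we get a non-zero $v\in\ov C$ with $Tv=0$ and $\hat\alpha_1(v)=0$. Then $\hat\alpha_1$ vanishes on the $(m+1)$-dimensional set $S(F)+\R_+v$, which is absurd.

(2) A positive projection onto $V_F$ maps $C$ into $F$, so the condition is sufficient. Conversely, let $v$ be an apex. If $b\in\partial F$ is smooth, then a non-zero element of $(v+b)^\perp$ does not vanish on $F$, by (1). Hence the image of the restriction map $v^\perp\to\ov{F^*}$ contains all positive forms vanishing at smooth points. As $\dim v^\perp\leq m$, this map is a linear isomorphism of closed cones, and we let $P_v$ be the transpose of its inverse. For any projection as in the statement, $v^\perp=\ov{F^*}\circ P_v$ for dimension reasons, so that $\Ker P_v$ is the annihilator of $v^\perp$. This gives uniqueness. The transpose of $P_v$ shows that $\alpha$ is an apex of $v^\perp$, and the last claim is (1) for $C^*$.

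(3) The two projections have the same kernel.
\end{proof}

A \emph{pointed cone} will now mean a triple $(F,v,x)$, where $F$ is a large face, $v$ is an apex of $F$, and $x\in F$. Its \emph{base point} is $p=v+x$, and we normalise $\alpha(v)=1$. Since $P_v$ and $\alpha$ have norm one at $p$, pointed cones converge to pointed cones when we renormalise at their base points. So $G$ acts cocompactly on the space $X$ of pointed cones.

\begin{lemma}\label{est}
There are $K,\theta>0$ such that for any $(F,v,x)\in X$,
\begin{align}
u&\leq K\big(P_vu+\alpha(u)v\big) &&\text{for } u\in\ov C,\label{eq:dom}\\
\|u\|_{v+sx}&\leq Ks^{-\theta}\|u\|_{v+x} &&\text{for } u\in\Ker\alpha \text{ and } s\geq1.\label{eq:contr}
\end{align}
Moreover, if $z$ is an apex of $F$ with $\alpha(z)=1$, then $\|z\|_p$ and $\|P_z\|_p$ are bounded in terms of $\dist_p(z-v,V_F)$.
\end{lemma}
\begin{proof}
The positive map $u\mapsto P_vu+\alpha(u)v$ does not vanish on $\ov C\smallsetminus\{0\}$. By cocompactness, $\|u\|_p\leq K\|P_vu+\alpha(u)v\|_p$ on $\ov C$. Apply this at the base point $P_vu+\alpha(u)v+\eps p$, and let $\eps\to0$, to get \eqref{eq:dom}.

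For $u\in\Ker\alpha$, the norm $\|u\|_{v+sx}$ decreases to $0$ by \eqref{eq:tangent}. By Dini's theorem and cocompactness it is at most $\frac12\|u\|_{v+x}$ for a uniform $s$. Iterating gives \eqref{eq:contr}.

Finally let $u\in z-v+V_F$ be bounded. By \eqref{eq:contr} there is a bounded $s$ such that $q=v+u+sx$ satisfies $q\asymp p$ uniformly. We have $q=z+P_zq$, and both terms lie in $\ov C$. Hence $z\leq q$ and $P_zq\leq q$.
\end{proof}

In particular $P_z$ depends continuously on $z$, and bounded sequences of apexes in $\{\alpha=1\}$ converge to apexes under renormalisation.

Let $z,z'$ be apexes of $F$ and $\beta\in\ov{F^*}$. We record that
\begin{equation}\label{eq:two}
z'-z\in V_F+(\Ker\beta P_z\cap\Ker\beta P_{z'})\quad\Longrightarrow\quad\beta P_zz'=\beta P_{z'}z=0,
\end{equation}
because these two numbers are then non-negative and opposite. It follows that an apex is determined by its class modulo $V_F$.

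\subsection{Paraboloids}

\begin{defi}
A \emph{paraboloid} of dimension $k$ over a large face $F$ is a set $A$ of apexes of $F$, contained in a level set of $\alpha$, whose image in $V/V_F$ is an affine subspace of dimension $k$. We put $W_A=V_F+\Span A$.
\end{defi}

Each $q\in\ov C\cap W_A$ with $\alpha(q)>0$ is uniquely the sum of a positive multiple of a point of $A$ and a point of $\ov F$. Hence the extremal points of $\ov C\cap W_A$ outside $\ov F$ are the multiples of the points of $A$, and each point of $C\cap W_A$ is the base point of a pointed cone. A \emph{pointed paraboloid} is a triple $(F,W_A,p)$ with $p\in C\cap W_A$. By Lemma~\ref{est}, $G$ acts cocompactly on the pointed paraboloids of dimension $k$.

\begin{lemma}[Separation]\label{sep}
Let $(F_n,z_n,x_n)\in X$, and let $A_n$ be a paraboloid of dimension $k$ over some $F'_n$, with $z_n\notin W_{A_n}$. Assume that, for the norm at $z_n+x_n$, the distance from $z_n$ to $W_{A_n}$ tends to $0$, and that the unit ball of $V_{F_n}$ lies within distance $o(1)$ of $V_{F'_n}$. Then there are $s_n\in(0,1]$ such that, after renormalising at $z_n+s_nx_n$, the faces $F_n$ and $F'_n$ converge to the same large face $F$, the $A_n$ converge up to scaling to a paraboloid $A$ over $F$, and $z_n$ converges to an apex of $F$ outside $W_A$.
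\end{lemma}
\begin{proof}
Let $d_n(s)=\dist_{z_n+sx_n}(z_n,W_{A_n})$. If $d_n(s)\leq\frac12$ for all $s>0$, then letting $s\to0$ gives $q\in W_{A_n}$ with $\frac12z_n\leq q\leq\frac32z_n$. This is impossible since $z_n$ is extremal. So for $n$ large there is $s_n\leq1$ with $d_n(s_n)=\frac12$.

For $s\leq1$ we have $\|su\|_{z_n+sx_n}\leq\|u\|_{z_n+x_n}$, with equality on $V_{F_n}$. Hence $V_{F_n}$ and $V_{F'_n}$ have the same limit, and $W_{A_n}$ contains a point at distance at most $\frac12+o(1)$ from the new base point. Such a point stays in a compact subset of $C$ under renormalisation, so the paraboloids converge. The limit of $z_n$ is at distance $\frac12$ from $W_A$.
\end{proof}

\section{Three lemmas on edges}\label{sec:edge}

A \emph{class} is a non-empty $G$-invariant set $\F$ of large faces, each having an apex, such that
\begin{itemize}
\item the pointed cones over members of $\F$ form a closed subset of $X$;
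\item a large face sharing an apex with a member of $\F$ belongs to $\F$;
\item the members of $\F$ are isomorphic to cones of a single minimal set.
\end{itemize}
The faces $v^\perp$, where $v$ ranges over the apexes of members of $\F$, then form a class $\F^*$ for $C^*$, and $\F^{**}=\F$. We fix a class $\F$ until the end of Section~\ref{sec:isol}.

\begin{defi}
Let $\xi\in\ov F\smallsetminus\{0\}$. An \emph{edge at $\xi$} is a paraboloid $A$ over $F$ such that $P_zz'\in\R_+\xi$ for all $z,z'\in A$. We denote by $t\geq0$ the largest dimension of an edge over a member of $\F$, and by $t^*$ the same number for $\F^*$.
\end{defi}

For such an edge, $U_A=\Span(\xi,A)$ has dimension $\dim A+2$, and $\ov C\cap U_A=\R_+\xi+\R_+A$. On $U_A$ we have $P_z=\varphi_z(\cdot)\,\xi$ for a linear form $\varphi_z$. If $\xi$ is seen as the vertical direction, then $A$ is the graph of a convex function on an affine space. This function is strictly convex because apexes are extremal, of class $\mathcal C^1$ because $\varphi_z$ is continuous in $z$, and superlinear because $\ov F\cap U_A=\R_+\xi$. Edges converge to edges under renormalisation at points of $C\cap W_A$, after rescaling $\xi$.

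\subsection{Filling in apexes}

The first lemma turns finitely many apexes into a continuum.

\begin{lemma}\label{rank}
Let $F\in\F$, and let $\beta\in\ov{F^*}$ be extremal. On the subspace spanned by $F$ and its apexes, the family formed by $\alpha$ and the forms $\beta P_z$, with $z$ an apex of $F$, has rank at most $t+2$.
\end{lemma}
\begin{proof}
Let $j+2$ be the rank; we shall construct an edge of dimension $j$. As the rank is lower semi-continuous, we may assume that $\beta$ vanishes at a smooth point $b\in\partial F$. Take $x\in F$ with $\beta(x)=1$. There are apexes $z_0,\dots,z_j,z'_0,\dots,z'_j$ in $\{\alpha=1\}$ such that $\alpha$ and the $\beta P_{z'_a}$ are independent on the span of $x,z_0,\dots,z_j$.

Renormalise at $z_0+x+nb$. By \eqref{eq:tangent} the vectors of $\Ker\beta$ converge to $0$, whereas $x$ converges to some $\xi\neq0$. We obtain a \emph{configuration}: a face $F\in\F$, a non-zero $\xi\in\ov F$, and apexes $z_a,z'_a$ in $\{\alpha=1\}$, any two of which satisfy $P_zz'=c(z,z')\xi$. Here the $c(z,z')$ are the original numbers $\beta P_zz'$.

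Consider all configurations with these same numbers. In each of them $\xi,z_0,\dots,z_j$ are independent, which identifies their span $U$ with $\R^{j+2}$. Point each configuration at $z_0+x$, for any $x\in F$ with $\|\xi\|_x=1$. By \eqref{eq:dom}, the pointed configurations form a compact space modulo $G$. The volume of the part of $\ov C\cap U$ lying in the unit ball of $\R^{j+2}$ is upper semi-continuous on this space. We choose a configuration that maximises it.

Each line of $U\cap\{\alpha=1\}$ parallel to $\xi$ meets $\ov C$: this follows from \eqref{eq:dom}, and from \eqref{eq:contr} in which $x$ tends to $\xi$. Let $u$ be the lowest point of $\ov C$ on such a line. We claim that $u$ is an apex. It is enough to check that $u+b'\in\partial C$ for any smooth $b'\in\partial F$. Let $\beta'\neq0$ be a positive form on $V_F$ vanishing at $b'$. If $\beta'(\xi)=0$, then $\beta'P_{z_0}$ vanishes at $u+b'$. Suppose that $\beta'(\xi)>0$ and $u+b'\in C$. Then $u-\eps\xi+b'\in C$ for some $\eps>0$. Renormalise at $z_0+x+nb'$. The vector $b'$ converges to $0$ and $\xi$ does not, so we obtain a configuration whose cone $\ov C\cap U$ contains both the previous one and $u-\eps\xi$. This contradicts maximality, and proves the claim.

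The points $u$ thus form a paraboloid of dimension $j$. If $u$ is a smooth point of $\ov C\cap U$, then the forms $\kappa P_u|_U$, for $\kappa\in\ov{F^*}$, are all proportional, so that $P_u(U)=\R\xi$. By continuity this holds for every $u$, and the paraboloid is an edge.
\end{proof}

\begin{lemma}\label{full}
Let $A\subset\{\alpha=1\}$ be a paraboloid over $F\in\F$, and let $z$ be an apex of $F$ with $\alpha(z)=1$. Then $z\in A$ in each of the following cases:
\begin{enumerate}
\item $A$ is an edge of dimension $t$ at an extremal point $\xi$, and for each $z'\in A$, one of $P_zz'$ and $P_{z'}z$ lies in $\R_+\xi$;
\item $\partial F$ contains a face of dimension at least $m'$, and $\dim A\geq t+m-1-m'$;
\item $t=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\beta$ extremal, let $\rho\leq t+2$ be the rank on $W_A$ of the family of Lemma~\ref{rank}. If $\rho=t+2$, then $z$ differs from a point of $W_A$ by a vector on which the whole family vanishes. By \eqref{eq:two}, we then have
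\begin{equation}\label{eq:mate}
\beta P_zz'=\beta P_{z'}z=0\quad\text{for some }z'\in A.
\end{equation}

In case (1), choose $\beta$ with $\beta(\xi)>0$. The form $\alpha$ and the $\varphi_{z'}$ span $U_A^*$, so $\rho=t+2$. By \eqref{eq:mate}, one of $P_zz'$ and $P_{z'}z$ is zero, so $z=z'$.

In case (3), any two apexes satisfy \eqref{eq:mate} for all $\beta$, since a single apex is a paraboloid with $\rho=2$. So they are equal.

In case (2), choose $\beta$ vanishing on the given face. The common kernel $L\subset W_A$ of the family has an image of dimension $\dim A+2-\rho$ in $V/V_F$. For $z'\in A$, the set $\Phi=\ov C\cap\Ker\beta P_{z'}$ lies in $\partial C$, so it has dimension at most $m$. By \eqref{eq:two} it contains the points of $A$ lying in $z'+L+V_F$. Therefore
\[\dim(\Phi\cap W_A)\geq m'+1+(\dim A+2-\rho)\geq m+(t+2-\rho).\]
Hence $\rho=t+2$ and $\Phi\subset W_A$, for every $z'$. By \eqref{eq:mate} we get $z\in W_A$, that is, $z\in A$.
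\end{proof}

\subsection{The Pencil lemma}

Let $H(F,\xi)$ be the identity component of the group of linear automorphisms of $F$ fixing the vector $\xi$. An element $h$ of this group is \emph{attracting} if $h^n$ converges to a map $\beta_h(\cdot)\,\xi$. Equivalently, the eigenvalue $1$ is simple and all the others have modulus less than $1$. We say that $\xi\in\ov F$ is \emph{good} if $H(F,\xi)$ has an attracting element and $\xi$ is an apex of some member of $\F$.

\begin{lemma}\label{pencil}
Assume $t\geq1$. Let $F,F'\in\F$ share an apex $v$, with perspectivity $\iota$. Let $\xi$ be an exposed point of $\ov F$ such that $\xi'=\iota\xi$ is different from $\xi$. Assume that $v$ lies in an edge $A$ over $F$ at $\xi$, and in an edge $A'$ over $F'$ at $\xi'$, both of dimension $t$. Then $\xi$ is good.
\end{lemma}
\begin{proof}
We first show that $A\subset W_{A'}$. Let $\beta_0$ expose $\xi$ in $\ov F$. For $z\in A$, the positive form $\beta_0P_z$ vanishes at $v$ and $\xi$. By \eqref{eq:dom} it vanishes at $\xi'$, and then on $A'$.

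Suppose that $A\not\subset W_{A'}$. Any non-empty open subset of $A$ spans $U_A$, so $A\smallsetminus W_{A'}$ accumulates at $v$. Fix $x\in F$. For $u\in V_F$ we have $u-\iota u\in\Ker P_v$, hence $\|u-\iota u\|_{nv+x}\to0$ by \eqref{eq:tangent}. So Lemma~\ref{sep} applies to $(F,z_n,x/n)$ and $A'$, if $z_n\in A\smallsetminus W_{A'}$ tends to $v$ fast enough. In the limit, $(F,\xi)$ and $(F',\xi')$ become a single isomorphic copy of $(F,\xi)$. It carries an edge of dimension $t$ at $\xi$, and an apex $z$ outside this edge such that $\beta_0P_z$ vanishes on the edge. This contradicts Lemma~\ref{full}(1).

Thus $U_A\subset W_{A'}$, and symmetrically $U_{A'}\subset W_A$. The point $\xi$ is extremal, and is not in $\ov{F'}$ since $\iota\xi\neq\xi$. So it is a multiple of a point of $A'$, and in particular an apex of $F'$. Likewise $\xi'$ is a multiple of some $z_1\in A$, with $z_1\neq v$. A point $z\in A\cap\ov{F'}$ satisfies $z=\iota P_vz\in\R\xi'$. Hence every $z\in A\smallsetminus\{z_1\}$ is a multiple of a point of $A'$, and so is an apex of both faces.

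For these $z$, the composition of perspectivities $h_z=P_vP'_z|_{V_F}$ is an automorphism of $F$ preserving $\R_+\xi$. It depends continuously on $z$, and $h_v=\id$. Let $z$ travel from $v$ to $z_1$. The maps $P'_z$ tend to infinity, since a finite accumulation point would both kill and fix $\xi'$. An accumulation point of $P'_z/\|P'_z\|$ is therefore a non-zero positive map vanishing on $F'$. By Lemma~\ref{basic}(1) it has the form $\alpha'(\cdot)\,u$, where $\alpha'$ is the form attached to $F'$. As $P'_z\xi\in\R_+\xi'$ and $\alpha'(\xi)>0$, we have $u\in\R_+\xi'$. So $h_z$, rescaled to fix $\xi$, converges to $\alpha'(\cdot)\,\xi/\alpha'(\xi)$. It is attracting for $z$ close to $z_1$.
\end{proof}

\section{An entropy argument}\label{sec:ent}

In this section we assume $t\geq1$.

\subsection{Framed edges}

A \emph{pointed edge} is an edge $A$ of dimension $t$ at some $\xi$, over some $F\in\F$, with a base point in $C\cap W_A$. Here $A$ and $\xi$ are taken up to scaling. By cocompactness we can choose a set $\mathcal E$ of pointed edges which is minimal among the non-empty closed sets invariant under $G$ and under change of base point.

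Let $r\geq2$ be the largest size of a frame in a member of $\F$. Let $Y$ be the space of tuples $y=(F,A,v,w_1,\dots,w_r)$, where $(w_i,\beta_i)_i$ is a frame of $F$, where $A$ is an edge of $\mathcal E$ at $w_1$, and where $v\in A$. We put $x=\sum_iw_i$, and take $v+x$ as the base point of $y$. The quotient $G\backslash Y$ is compact. By Lemmas~\ref{frame} and \ref{full}(1) and by \eqref{eq:dom}, the vectors $v,w_1,\dots,w_r$ determine $y$ and the $\beta_i$.

The space $Y$ is not empty. Indeed, after renormalising an edge of $\mathcal E$ at $\xi$, we may assume that its face has a frame of size $r$, and that $\beta_1(\xi)=1$. If we renormalise again at $v+w_1+n(w_2+\dots+w_r)$, then $\xi$ and $w_1$ have the same limit, by Lemma~\ref{frame}.

The torus $\R_{>0}^r$ acts on $G\backslash Y$ by scaling the $w_i$. Consider a partition of $\{v,w_1,\dots,w_r\}$ into two non-empty parts, and let $y_\eps$ be obtained from $y$ by multiplying the second part by $\eps$. We call $y$ \emph{recurrent} if, for every such ordered partition, there are $\eps_n\to0$ and $g_n\in G$ with $g_ny_{\eps_n}\to y$. By Poincar\'e's theorem, almost every point is recurrent for any torus-invariant probability measure.

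\begin{lemma}\label{rec}
Let $y$ be recurrent, let $e,e'$ be the sums of the two parts of a partition, and let $E$ be the face of $e$. Then there is a positive projection $V\to V_E$ which kills $e'$, and the restriction map $\Span(e'^\perp)\to V_E^*$ is injective.
\end{lemma}
\begin{proof}
Apply Fact~\ref{zoom} with $o=e'$. Then $Se=e$, so $S$ is an automorphism of $V_E$. Also $Re=0$ and $Re'=e'$. So $ST$ is the required projection. Moreover $R(V)\subset V_{E'}$, where $E'$ is the face of $e'$. The map $\varphi\mapsto\hat\varphi$ is an injective, hence surjective, endomorphism of $\Span(e^\perp)$. If $\hat\varphi$ vanishes on $V_{E'}$, then $\varphi=\hat\varphi R=0$. This is the second claim with the two parts exchanged.
\end{proof}

Let $Z(y)$ be the set of $\xi\in\ov F\smallsetminus\{0\}$ such that $v$ lies in an edge of dimension $t$ at $\xi$ over $F$.

\begin{lemma}\label{hopf}
If $y$ and $y'$ are recurrent and have the same apex $v$, then the perspectivity $\iota:F\to F'$ maps $Z(y)$ onto $Z(y')$.
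\end{lemma}
\begin{proof}
Take $g_nv\to v$ and $\eps_ng_nw_i\to w_i$, with $\eps_n\to0$. The maps $\eps_ng_n|_{V_F}$ subconverge to an isometry $k$ of $(V_F,\|\cdot\|_x)$. By \eqref{eq:tangent}, the maps $\eps_ng_n\iota$ have the same limit. Since edges converge to edges, $k$ maps $Z(y)\cup\iota^{-1}Z(y')$ into $Z(y)$. These sets meet the unit sphere in compact sets, and an isometric embedding of a compact metric space into itself is onto. So $\iota^{-1}Z(y')\subset Z(y)$, and we conclude by symmetry.
\end{proof}

\subsection{Invariant measures}

Suppose given, for each edge of $\mathcal E$, a connected unipotent subgroup $N\subset H(F,\xi)$ which is independent of the base point and depends continuously and equivariantly on the pointed edge. The trivial group is allowed. The \emph{leaf} of $y\in Y$ is the set of points
\[y(n,z)=(F,A,z,nw_1,\dots,nw_r),\qquad n\in N,\ z\in A.\]
The leaves are $\mathcal C^1$ submanifolds of $V^{r+1}$ which vary continuously, so they form a lamination. Each carries a volume, defined up to a constant: the product of Haar measure on $N$ and Lebesgue measure on the affine space $A\subset V/V_F$. A probability measure on $G\backslash Y$ is \emph{leafwise uniform} if, in every flow box of $Y$, the conditional measures of its lift are proportional to this volume.

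\begin{lemma}\label{measure}
There is a torus-invariant leafwise uniform probability measure on $G\backslash Y$.
\end{lemma}
\begin{proof}
The leafwise uniform measures form a compact convex set preserved by the torus. By the Markov--Kakutani theorem, it is enough to show that it is not empty. As in \cite{GP}, we look for compact subsets of one leaf whose boundaries have bounded neighbourhoods of negligible relative volume. Up to a negligible part, such sets meet any flow box in whole plaques, so any weak limit of their normalised volumes is leafwise uniform.

Take the product of a F\o lner sequence in $N$ with the sets $A_j=\{z\in A:P_vz\leq jw_1\}$, which are convex modulo $V_F$. Modulo $V_F$, the set $A_j$ contains the ball of radius $\frac12$ around $v$ for the norm $\|\cdot\|_{v+jw_1}$ of $U_A$. If $z\in A_j$ and $P_zz'\leq Kw_1$, then $\|z'-z\|_{v+jw_1}=O(j^{-\theta})$ by \eqref{eq:dom} and \eqref{eq:contr}. So a bounded neighbourhood of $\partial A_j$ lies between two dilates of $A_j$ with ratios tending to $1$.
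\end{proof}

\subsection{Almost every edge is good}

We use the following consequence of \cite[Lem.\,4]{BHR}. That lemma gives a measurable partition, different from the partition into points modulo null sets, whose atoms consist of mutually asymptotic points.

\begin{fait}[Blanchard--Host--Ruette]\label{bhr}
Let $f$ be a homeomorphism of a compact metric space, and $\nu$ an ergodic probability measure of positive entropy. Any set of full measure contains two distinct points $y,y'$ with $d(f^ny,f^ny')\to0$ as $n\to+\infty$.
\end{fait}

\begin{prop}\label{key}
Let $\mu$ be as in Lemma~\ref{measure}. Then $w_1$ is good for $\mu$-almost every $y$.
\end{prop}
\begin{proof}
Let $Z_0(y)$ be the set of exposed points of $\ov F$ which belong to $Z(y)$ and are not good. Let $I(y)$ be the set of indices $i$ such that $\beta_i$ does not vanish on $Z_0(y)$. Both are constant along torus orbits. Suppose that the proposition fails. Then, for some $I\ni1$, the invariant set $Y_I=\{y:I(y)=I\}$ has positive measure. For $y\in Y_I$ we have $Z_0(y)\subset\ov E$, where $E$ is the face of $w_I$.

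\smallskip
{\bf First step:} For almost every $y\in Y_I$, we have $w_i\in\Span Z_0(y)$ for all $i\in I$.

Pick $u\in Z_0(y)$ with $\beta_i(u)=1$, and replace $w_i$ by $\eps w_i$, with $\eps\to0$. By Lemma~\ref{frame}, the vectors $\eps u$ and $\eps w_i$ have the same limit under any renormalisation at the base points. Thus the measurable function $\dist_{v+x}(w_i,\Span Z_0(y))$ tends to $0$ along every orbit in $Y_I$ of a measure-preserving flow. By Poincar\'e recurrence it vanishes almost everywhere.

\smallskip
{\bf Second step:} The map $f$ which divides by $2$ all the $w_i$, $i\in I$, has positive entropy on $Y_I$.

Consider two points of a small plaque, with apexes $z,z'$, whose orbits under $f$ stay very close up to time $n$. The lifted orbits also stay close, up to scaling, so that
\[z'\leq2\Big(z+2^{-n}w_I+\sum_{j\notin I}w_j\Big).\]
Applying $\beta_1P_z$ gives $P_zz'\leq2^{1-n}w_1$. By \eqref{eq:dom} and \eqref{eq:contr}, we get $\|z'-z\|_{z+x}\leq K2^{-\theta n}$. Since $t\geq1$ and $\mu$ is leafwise uniform, every Bowen ball of length $n$ and small fixed radius has measure at most $K2^{-\theta n}$. So any partition of small diameter has positive entropy for the normalised restriction of $\mu$ to $Y_I$.

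\smallskip
{\bf Third step:} We reach a contradiction.

Apply Fact~\ref{bhr} to a typical ergodic component of positive entropy. We get two distinct asymptotic points $y,y'$ of $Y_I$, which are recurrent and satisfy the first step. Lift them to $Y$ so that the orbits are asymptotic up to scalars $\lambda_n$. The base points of $f^ny$ decrease, so the corresponding norms increase. Hence $\lambda_nv'\to v$, and $\lambda_nw'_j\to w_j$ for $j\notin I$. After rescaling $y'$, we have $\lambda_n\to1$, $v'=v$, and $w'_j=w_j$ for $j\notin I$.

By Lemma~\ref{hopf}, $\iota Z(y)=Z(y')$. By Lemma~\ref{pencil}, $\iota$ therefore fixes each point of $Z_0(y)$, and $\iota^{-1}$ fixes each point of $Z_0(y')$. A point fixed by the isomorphism $\iota$ is exposed, or good, in $\ov F$ if and only if it is so in $\ov{F'}$. Thus $Z_0(y)=Z_0(y')$. By the first step, $w'_i\in V_E$ for $i\in I$.

Let $\Pi$ be the positive projection onto $V_E$ given by Lemma~\ref{rec}. It maps the base point of $f^ny$ to $2^{-n}w_I$. As the orbits are asymptotic, $\|w_i-\lambda_n\Pi w'_i\|_{w_I}\to0$ for $i\in I$. So $w_i=\Pi w'_i=w'_i$. Hence $y=y'$, which is absurd.
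\end{proof}

\section{A paraboloid containing all the apexes}\label{sec:big}

\subsection{A unipotent group}

We keep the assumption $t\geq1$. For an edge of $\mathcal E$, let $\mathfrak h$ be the Lie algebra of $H(F,\xi)$. Let $\mathfrak n$ be its largest ideal consisting of nilpotent endomorphisms, and $N=\exp\mathfrak n$. The dimensions of $\mathfrak h$ and then of $\mathfrak n$ are upper semi-continuous and independent of the base point. By minimality of $\mathcal E$ they are constant, so $\mathfrak h$ and $\mathfrak n$ vary continuously.

\begin{lemma}\label{group}
For any edge of $\mathcal E$, the positive forms $\beta$ on $V_F$ which vanish at a smooth point of $\partial F$ and satisfy $\beta(\xi)=1$ lie in a single $N$-orbit $\mathcal B$.
\end{lemma}
\begin{proof}
By Proposition~\ref{key} for the trivial group, $H(F,\xi)$ has an attracting element for some edge of $\mathcal E$. This condition is open and independent of the base point, so by minimality it holds on all of $\mathcal E$. By cocompactness there is $K$ such that, for every $x\in F$, some attracting $h$ satisfies $\beta_h(x)\|\xi\|_x\leq K$.

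Let $h$ be attracting. Let $\mathbf H$ be the Zariski closure of $H(F,\xi)$, and $\mathbf U$ its unipotent radical, with Lie algebra $\mathfrak u$. By \cite{mostow}, $\mathbf H=\mathbf L\ltimes\mathbf U$ with $\mathbf L$ reductive and containing the semi-simple part of $h$. The group $\mathbf L$ fixes a point of the affine hyperplane $\{\beta(\xi)=1\}$, which can only be $\beta_h$. So $\mathbf H\beta_h=\mathbf U\beta_h$, and this set is closed and connected, as is any unipotent orbit. The element $h$ acts on its tangent space at $\beta_h$ without eigenvalue $1$. That space is therefore the image of
\[(\mathrm{Ad}\,h-1)\,\mathfrak u\ \subset\ \mathfrak u\cap[\mathrm{Lie}\,\mathbf H,\mathrm{Lie}\,\mathbf H]\ =\ \mathfrak u\cap[\mathfrak h,\mathfrak h]\ \subset\ \mathfrak u\cap\mathfrak h\ =\ \mathfrak n,\]
where the first equality is Chevalley's theorem. Since $N$ is normal in $\mathbf U$, all its orbits in $\mathbf U\beta_h$ are open. So $\mathcal B:=\mathbf H\beta_h$ is a closed $N$-orbit. It contains $\beta_{h'}=\lim_n\beta_h\circ h'^n$ for any other attracting $h'$.

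Let $\beta$ be as in the statement, vanishing at the smooth point $b$, and let $o\in F$. For $x=b+\eps o$ we have $\|\xi\|_x\geq1/(\eps\beta(o))$. So some $\beta_h\in\mathcal B$ satisfies $\beta_h(b)+\eps\beta_h(o)\leq K\eps$. These forms converge to $\beta$ as $\eps\to0$, whence $\beta\in\mathcal B$.
\end{proof}

\subsection{Construction of the paraboloid}

The paraboloid naturally appears in the dual cone.

\begin{prop}\label{dual}
If $t\geq1$, then $t^*\geq t$. Moreover there is $m'$ such that every member of $\F^*$ has a face of dimension at least $m'$ in its boundary, and some member of $\F^*$ carries a paraboloid of dimension at least $t+m-1-m'$.
\end{prop}
\begin{proof}
Apply Section~\ref{sec:ent} with the above groups $N$. We can choose $y\in Y$ recurrent, such that $\xi=w_1$ is good and $y(n,z)$ is recurrent for almost all $(n,z)$. Let $b=w_2+\dots+w_r$, let $F_1$ be the face of $b$, and set $m'=\dim F_1$. The point $b$ is smooth in $\partial F$, and $\ov{F_1}=\ov F\cap\Ker\beta_1$. So $\mathcal B=N\beta_1$, and by Lemma~\ref{group},
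\begin{equation}\label{eq:cover}
N\ov{F_1}\text{ contains every smooth point of $\partial F$ whose supporting form is positive on $\xi$.}
\end{equation}
These points have positive measure in $\partial F$. Hence $\dim\mathcal B\geq m-1-m'$.

By Lemma~\ref{rec} there is a positive projection $\Pi:V_F\to V_{F_1}$ which kills $\xi$. By \eqref{eq:cover}, the points $q\in n\ov{F_1}+\R_+\xi$, for $n\in N$, are dense in $F$, and they satisfy $n\Pi n^{-1}q\leq q$. So every limit of $F$ has a positive projection of rank $m'$ which kills a non-zero point of the closed cone. Transposing, we see that every member of $\F^*$ has a boundary face of dimension at least $m'$.

Since $\xi$ is good, $F^\sharp=\xi^\perp$ belongs to $\F^*$. We normalise its apexes to take the value $1$ on $\xi$.

\smallskip
{\bf First step:} The forms $\beta P_z$, for $\beta\in\mathcal B$ and $z\in A$, are apexes of $F^\sharp$.

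Let $y(n,z)$ be recurrent, and $\beta=\beta_1\circ n^{-1}$. The form $\beta P_z$ vanishes at $z+nb$. By Lemma~\ref{rec}, the face of $z+nb$ has dimension at least $\dim\xi^\perp=m$, and $\xi$ is an apex of it. So $\beta P_z$ is an apex of $F^\sharp$, by Lemma~\ref{basic}(2). The general case follows by continuity.

\smallskip
{\bf Second step:} The face $E$ of $\xi+v$ spans $U_A$.

Note that $E$ is also the face of $\xi+z$ for any $z\in A$, and that $P_z(\ov E)=\R_+\xi$. Let $u\in\partial E$ with $\alpha(u)=1$. For almost every $n$, Lemma~\ref{rec} gives a positive projection onto $V_E$ which kills $nb$, so that $u+n\ov{F_1}\subset\partial C$. By continuity this holds for all $n$. If $b'\in\partial F$ is killed by a non-zero positive form $\beta'$ with $\beta'(\xi)=0$, then $\beta'P_v$ vanishes at $u+b'$. Together with \eqref{eq:cover}, this shows that $u$ is an apex of $F$. By Lemma~\ref{full}(1), $u\in A$. The other points of $\partial E$ are multiples of these or of $\xi$, so $V_E=U_A$.

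\smallskip
{\bf Third step:} The apexes $\beta P_z$ form an immersed smooth manifold modulo $\Span F^\sharp$.

Choose $z_0,\dots,z_t\in A$ such that $\alpha,\varphi_{z_0},\dots,\varphi_{z_t}$ is a basis of $U_A^*$, and write $\varphi_z=c(z)\alpha+\sum_ia_i(z)\varphi_{z_i}$. The map $z\mapsto a(z)$ is the gradient of a strictly convex superlinear $\mathcal C^1$ function. So it is a homeomorphism onto the affine space $\{\sum_ia_i=1\}$. For $\beta=\beta_1\circ n^{-1}$, the forms $\alpha$ and $\beta P_z$ belong to $(nb)^\perp$. For almost every $n$, the span of $(nb)^\perp$ restricts injectively to $U_A$, by Lemma~\ref{rec} and the second step. Hence
\[\beta P_z=c(z)\alpha+\sum_ia_i(z)\,\beta P_{z_i}\]
for almost all, and so for all, $\beta\in\mathcal B$. As $\alpha\in\xi^\perp$, the class of $\beta P_z$ modulo $\Span F^\sharp$ is a smooth function $\Psi(\beta,a)$, affine in $a$.

The map $\Psi$ is an immersion. Indeed, elements of $\xi^\perp$ restrict on $U_A$ to multiples of $\alpha$, so restriction to $U_A$ recovers $a$. Restriction to $V_F$ recovers $\beta$ modulo the span of the elements of $\ov{F^*}$ vanishing at $\xi$. This last map is injective on $\mathcal B$, since an apex is determined by its class. It is $N$-equivariant, so it is an immersion.

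In particular $\{\beta_1P_z:z\in A\}$ is a paraboloid of dimension $t$ over $F^\sharp$. Let $\psi,\psi'$ be two of its points. The projection attached to $\psi$ is the transpose of the projection $Q$ onto the span of the large face $\psi^\perp$ which kills $\xi$. Since $Qb=b$, the form $\psi'\circ Q$ vanishes at $\xi+b\in F$, so it lies in $\R_+\alpha$. This paraboloid is thus an edge, and $t^*\geq t$.

\smallskip
{\bf Fourth step:} We flatten this manifold.

Fix Euclidean structures. Choose $z_*\in A$ at which a ball contained in the epigraph of $A$ is tangent to $A$. Choose $b_*\in\partial F$ at which a ball contained in $\ov F$ is tangent to $\partial F$, and whose supporting form $\beta_*$ satisfies $\beta_*(\xi)=1$. Then $\beta_*\in\mathcal B$. Let $\psi_*=\beta_*P_{z_*}$, and use local coordinates $\omega\in\R^k$ for $(\beta,a)$, centred at $(\beta_*,a(z_*))$, where $k=t+\dim\mathcal B$. Because of the tangent balls,
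\begin{equation}\label{eq:strong}
\beta P_z(b_*+z_*)=\beta(b_*)+\varphi_z(z_*)\geq K^{-1}|\omega|^2\quad\text{for $\omega$ small,}
\end{equation}
whereas $\psi_*(b_*+z_*)=0$.

Fix $\chi$ in the relative interior of $F^\sharp$. Let $\|\cdot\|_s$ be the norm on $V^*/\Span F^\sharp$ induced by the norm at $\psi_*+s\chi$. We make two observations.
\begin{itemize}
\item For each $M$ there is $M'$ such that, for $\omega$ small, $\|\Psi(\omega)-\Psi(0)\|_s\leq M+1$ implies $|\omega|<M'\sqrt s$. Indeed, by Lemma~\ref{est} the corresponding apex is at most a constant times $\psi_*+s\chi$, and we apply \eqref{eq:strong}.
\item If $|\omega|\leq M'\sqrt s$, then $\|\Psi(\omega)-\Psi(0)-d\Psi_0\,\omega\|_s\to0$ uniformly as $s\to0$. Indeed this vector has a representative $su$, with $u$ bounded and killed by the projection attached to $\psi_*$, and $\|su\|_{\psi_*+s\chi}=\|u\|_{\chi+\psi_*/s}\to0$ by \eqref{eq:tangent}.
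\end{itemize}
Let $s$ be small and $\|d\Psi_0\,\omega\|_s\leq M$. Then $|\omega|<M'\sqrt s$, since otherwise the multiple of $\omega$ of length $M'\sqrt s$ would contradict the two observations. So any bounded part of the affine space $\Psi(0)+d\Psi_0(\R^k)$ lies within distance $o(1)$ of classes of apexes. Renormalising at $\psi_*+s\chi$ with $s\to0$, we obtain a paraboloid of dimension $k\geq t+m-1-m'$.
\end{proof}

We now drop the assumption on $t$.

\begin{cor}\label{complete}
We have $t=t^*$. There is $k\geq t$ such that some member of $\F$ carries a paraboloid of dimension $k$, and any paraboloid of dimension $k$ over any $F\in\F$ contains all the apexes of $F$, up to scaling.
\end{cor}
\begin{proof}
Proposition~\ref{dual}, applied to $\F$ and $\F^*$, gives $t=t^*$. If $t=0$, take $k=0$ and use Lemma~\ref{full}(3). Otherwise apply Proposition~\ref{dual} to $\F^*$, noting that $m'\leq m-1$, and use Lemma~\ref{full}(2).
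\end{proof}

\section{Proof of Theorems~\ref{thm:div} and \ref{thm:main}}\label{sec:proof}

\subsection{A periodic slice}

The second half of the next proof follows Vey's method \cite{vey} of producing central elements from an invariant subspace.

\begin{lemma}\label{periodic}
There is a paraboloid $A$ of dimension $k$ over some $F\in\F$ such that the stabiliser $G_L$ of $L=\Span A$ preserves $W=W_A$ and acts cocompactly on $C\cap W$. If $L\neq W$, then $G_L$ has a non-scalar central element.
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the set of pointed paraboloids of dimension $k$ over members of $\F$ for which $\dim\Span A$ is smallest. This dimension is lower semi-continuous, so $\mathcal S$ is closed and $\Span A$ is continuous on it.

We claim that $\Span A$ is locally constant on $\mathcal S$. Otherwise, there are two sequences $A_n,A'_n$ in $\mathcal S$ with the same limit and with different spans. Choose convergent bases of $\Span A_n$ made of points of $A_n$. If such a basis lies in $W_{A'_n}$, then for $n$ large it consists of extremal points outside $\ov{F'_n}$, so it lies in $\Span A'_n$; this is excluded. So Lemma~\ref{sep} applies to one of the basis vectors and to $A'_n$. Its conclusion contradicts Corollary~\ref{complete}, and the claim is proved.

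Fix $A$ in $\mathcal S$. By the claim, $G_L$ acts cocompactly on the set $\mathcal S_L$ of elements of $\mathcal S$ with span $L$. We deduce the following.
\begin{equation}\label{eq:inv}
\text{A $G_L$-invariant subspace which meets $C$ contains $W_{A'}$ for all $A'$ in $\mathcal S_L$.}
\end{equation}
Indeed, let $\eta$ be extremal in $\ov C\cap W_{A'}$, hence in $\ov C$, and let $p\in C\cap W_{A'}$. By cocompactness the subspace contains points $q_n\asymp\eta+p/n$, and these accumulate on positive multiples of $\eta$.

Let $e$ be in the relative interior of $\ov C\cap L$, and let $p\in C\cap W$. Take $s_n\to\infty$ and $g_n\in G_L$ such that $g_n(p+s_ne)$ converges in $C$. For $\gamma\in G_L$ we have $\gamma(p+s_ne)\asymp p+s_ne$. So the sequence $g_n\gamma g_n^{-1}$ is bounded in $G$ with constant determinant, and takes finitely many values. After extraction it is constant for all $\gamma$ in a finite set with the same linear span as $G_L$. Then $c_n=g_n^{-1}g_1$ is central in $G_L$, and $c_np\asymp p+s_ne$.

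Being central, $c_n$ satisfies $c_nq\asymp q$ uniformly on $C\cap W$, for $n$ fixed. So all extremal points of $\ov C\cap W$ are eigenvectors of $c_n$, with positive eigenvalues. As $A$ is connected, $c_n$ is a scalar $\lambda(n)$ on $L$. Write $p=z+\sum_i\eta_i$, with $z$ an apex and the $\eta_i$ extremal in $\ov F$, and let $\lambda_i(n)$ be the eigenvalue of $\eta_i$. Applying $\alpha$ to $c_np\asymp p+s_ne$ gives $\lambda(n)\asymp s_n$. We may assume that each $\lambda_i(n)/s_n$ converges. If the limit is positive, then $\eta_i\leq Ke$. Fix $n$ so large that $\lambda_i(n)\neq\lambda(n)$ for the other indices.

Let $L'$ be the span of the eigenvectors of $c_n$ in $\ov C$ with eigenvalue different from $\lambda(n)$. It is $G_L$-invariant. Since $c_n$ preserves $F$, we have $\alpha\circ c_n=\lambda(n)\alpha$. So $\alpha$ vanishes on these eigenvectors, and $L'\subset V_F$. Moreover $p\leq Ke+q$ for some $q\in L'$, so $L+L'$ meets $C$. By \eqref{eq:inv}, $W=L+L'$, and $W_{A'}=W$ for all $A'$ in $\mathcal S_L$. The lemma follows.
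\end{proof}

\subsection{Structure and isolation of the slice}\label{sec:isol}

By Vey's theorem, $C\cap W$ is a direct sum of irreducible divisible cones. As $F$ is large, we have
\[C\cap W=B\oplus\Sigma\qquad\text{and}\qquad F=B\oplus\Phi,\]
where $\Sigma$ is one irreducible factor, $B$ is the sum of the others, and $\Phi$ is a face of $\partial\Sigma$ of maximal dimension. The apexes lie in $\ov\Sigma$, and $\ov\Sigma=\ov\Phi+\R_+A$.

If $\dim\Phi=0$, then $\Sigma$ is a ray and $k=0$. If $\dim\Phi=1$, then $\Sigma$ is strictly convex. If $\dim\Phi\geq2$, then $(\partial\Phi\smallsetminus\{0\})+\R_{>0}A$ is a non-empty open subset of $\partial\Sigma$ without extremal points. By Fact~\ref{blayac}, $\Sigma$ is then symmetric, necessarily of higher rank.

Let $\F(B,\Sigma)$ be the set of cones $B\oplus\Phi'$, where $\Phi'$ is a face of $\partial\Sigma$ of maximal dimension. They have dimension $m$, so they are large faces of $C$.

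\begin{lemma}\label{isol}
The set $\F(B,\Sigma)$ is contained in $\F$. Each of its members spans $W$ together with its apexes. A large face sharing an apex with a member is a member. The pointed cones over the members form an open and closed subset of $X$.
\end{lemma}
\begin{proof}
Let $F'=B\oplus\Phi'$. The extremal points of $\ov\Sigma\smallsetminus\ov{\Phi'}$, suitably scaled, form a paraboloid of dimension $k$ over $F'$. If $\Sigma$ is symmetric, this is because its automorphisms permute the faces $\Phi'$ transitively. If $\Sigma$ is strictly convex, this is because its boundary is $\mathcal C^1$ \cite{CD1}. In particular $F'$ shares an apex with $F$, so $F'\in\F$. By Corollary~\ref{complete}, $F'$ has no other apex.

Let $F''$ be a large face sharing an apex $v$ with $F'$. If $k=0$ then $t^*=0$, so $v^\perp$ has only one apex up to scaling, and $F''=F'$. Assume $k>0$. It is enough to prove that $F''\subset W$, since $F''+v\subset C$ then forces $B\subset\ov{F''}$. For $\eta$ extremal in $\ov{F'}$, we have $\iota\eta\leq K(\eta+v)$ by \eqref{eq:dom}. So it is enough to show that the face of $\eta+v$ in $C$ lies in $W$.

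If $\eta\in\ov B$, or if $\Sigma$ has higher rank, then $\eta+v$ lies in the closure of a member of $\F(B,\Sigma)$, and we are done. Otherwise $\Sigma$ is strictly convex, $B\neq0$ because $m\geq2$, and $\Phi'=\R_{>0}\eta$. The face of $\eta+v$ is the face $E$ of $C$ containing $\Sigma$. The flow which scales $B$ acts on a compact quotient of $C\cap W$, so it has a point which is recurrent in both directions. As in Lemma~\ref{rec}, we get a positive projection onto $V_E$ which kills $B$, and a positive projection onto $V_B$ which kills $E$. Since $\partial F'=\ov B\cup(\partial B+\R_+\eta)$, these show that every $u\in\partial E\smallsetminus\R_+\eta$ is an apex of $F'$. Hence $\partial E\subset W$, and $E\subset W$.

The set of pointed cones over the members is closed, since membership means $B\subset\ov{F'}\subset W$. Let $(F_n,v_n,x_n)$ converge in $X$ to a pointed cone over $F'$. If $v_n\notin W$ for infinitely many $n$, then Lemma~\ref{sep} contradicts Corollary~\ref{complete}. So for $n$ large, $v_n$ is an extremal point of $\ov C\cap W$ outside $\ov{F'}$, that is, an apex of $F'$. Therefore $F_n$ is a member.
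\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider all pairs $(B,\Sigma)$ obtained as above, from all classes, and their translates under $G$. We claim that every large face with an apex belongs to some $\F(B,\Sigma)$. Suppose not. By Lemma~\ref{isol}, the remaining faces are stable under renormalisation of pointed cones and under sharing an apex. Choose a minimal set among the limits of one of them. The remaining faces isomorphic to a cone of this minimal set form a class. By Lemma~\ref{isol} this class contains some $\F(B,\Sigma)$, which is absurd.

The sets $\F(B,\Sigma)$ are the equivalence classes of the relation generated by sharing an apex, and each of them determines $W$, $B$ and $\Sigma$. They induce a $G$-invariant partition of $X$ into open sets. By cocompactness there are finitely many pairs $(B,\Sigma)$ modulo $G$.

It remains to treat an arbitrary large face $F_0$, which is not yet known to have an apex. Let $e\in F_0$, $o\in C$ and $p_\eps=e+\eps o$. By Fact~\ref{zoom}, any renormalisation of $(V_{F_0},p_\eps)$ with $\eps\to0$ converges to $(V_F,p)$, for the pointed cone $(F,v,x)=(S(F_0),Ro,Se)$. So there are pointed cones, with faces $F_\eps$, for which the span of the face and the base point are at distance $o(1)$ from $V_{F_0}$ and $p_\eps$, for the norm at $p_\eps$.

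The pair $(B,\Sigma)$ attached to a pointed cone depends only on its face, and is locally constant on $X$. By cocompactness, two pointed cones for which $(V_F,p)$ are close enough have the same pair. So the pair attached to $F_\eps$ is locally constant, hence constant, for $\eps$ small. Let $W$ be its span. For $u\in V_{F_0}$, the norm $\|u\|_{p_\eps}$ is bounded, so $\dist_{p_\eps}(u,W)\to0$. As the norms increase when $\eps$ decreases, $u\in W$. Thus $F_0$ is a large face of $B\oplus\Sigma$, and its closure contains $B$ or $\Sigma$. It does not contain $\Sigma$, because the apex of our pointed cone over $F_\eps$ is a unit vector of $\ov\Sigma$ at distance $1$ from $V_{F_\eps}$. Hence $F_0\in\F(B,\Sigma)$.

The family of pairs is determined by $\Omega$ alone, so it is invariant under the original group $\Gamma$, even if that group has torsion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:div}]
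A face of maximal dimension is a join $B*\Phi$ as in Theorem~\ref{thm:main}, where $\Phi$ is empty, a point, or symmetric. It is therefore divisible. For a given $\Sigma$, all the faces $\Phi$ are projectively equivalent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\Lambda\subset\Gamma$ be the image of the group $G_L$ of Lemma~\ref{periodic}. If $B=0$, then $\Lambda$ is a cocompact lattice in a simple Lie group of higher rank, so it contains $\Z^2$ \cite{PR}. If $B\neq0$, then $L\neq W$, so the centre of $\Lambda$ contains an element of infinite order. If the quotient of $\Lambda$ by its centre has an element of infinite order, we are done. Otherwise this quotient is a finitely generated linear torsion group, hence is finite. Then $\Lambda$ is virtually abelian, and has rank at least $2$ since it divides a convex set of dimension at least $2$.
\end{proof}

\end{document}
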